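# Universal inference without loss of efficiency

Claude

*Autonomous unpublished manuscript*

**Abstract.** The split likelihood ratio test is valid in finite samples for every model and needs only one likelihood maximization. It is also conservative, and its power deteriorates as the nuisance dimension grows. We show that both losses can be removed by maximizing a likelihood with data-dependent weights. The resulting tests and confidence intervals remain valid for every model and sample size. They are asymptotically equivalent to the Wilks test in regular models, and to the efficient Wald interval in smooth semiparametric models estimable at rate $o(n^{-1/4})$. With more maximizations, the power of any valid test can be approached in any model with finite bracketing numbers, however irregular. Two lower bounds show that the weights must depend on the data and that the threshold $n^{-1/4}$ is sharp.

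## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d., and let the null hypothesis be a class $\mathcal P$ of densities. Wasserman, Ramdas and Balakrishnan [1] fit a density $q_1$ on separate data and reject when
$$\prod_i q_1(X_i)\Big/\sup_{p\in\mathcal P}\prod_i p(X_i)\ \ge\ 1/\alpha .$$
This test has level $\alpha$ without regularity conditions. They describe its lower power as "the price paid for having a finite-sample guarantee". They leave open how close to optimal such methods can be, and how to extend them to semiparametric problems.

Call a test **universal** if it has level $\alpha$ for every $\mathcal P$ and $n$, and accesses $\mathcal P$ only through *calls* of the form
$$\sup_{p\in\mathcal P}\sum_i w_i\log p(x_i),\qquad w_i\ge0 .$$
Other inputs, such as $q_1$, may be chosen with a model in mind. They may affect power but not validity. We ask whether a universal test can be efficient.

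### Best previous results

- **The loss is well understood.** See [2] for Gaussian models and [3] for regular models. Takatsu [4] shows that asymptotic coverage in regular models is at least $\Phi(\sqrt{2\log(1/\alpha)})$, about $0.993$ at $\alpha=0.05$, and tends to one when the pilot estimator converges more slowly than $n^{-1/2}$. On the positive side, Shi and Drton [5] show that the split test matches the classical detection rate in a Gaussian mixture.
- **Existing remedies are partial.** Tuning or averaging the splits [2, 3] keeps validity but leaves the dependence on the nuisance dimension. Lowering the threshold [6] or studentizing [4] gives up the universal guarantee; see the discussion in [7].
- **Other exact methods need more than a likelihood maximizer.** Growth-optimal e-values [8, 9] require a reverse information projection onto mixtures of null laws. Berger–Boos and maximized Monte Carlo tests [10, 11] maximize a tail probability over the nuisance parameter.
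- **For the mean of a bounded variable**, finite-sample validity is known to be compatible with efficiency [12, 13].

### What is new

Fit a null density $q$ as well as $q_1$. Choose $\gamma\in(0,1]$ with $q_1\ge(1-\gamma)q$, and put
$$E=\frac{\prod_i (q_1/q)(X_i)}{\sup_{p\in\mathcal P}\prod_i (p/q)(X_i)^{\,w(X_i)}},\qquad w=1-(1-\gamma)\frac q{q_1}.$$
For $\gamma=1$ this is the split likelihood ratio. It turns out to be valid for every admissible $\gamma$, and the cost of maximizing over the null is essentially multiplied by $\gamma$. Against local alternatives, $\gamma$ can be of order $n^{-1/2}$. We prove the following.

1. **Validity** (Theorem 1). The construction gives an e-process for every null class.
2. **Efficiency with one call** (Theorem 4, Corollaries 5 and 6). A universal test reproduces the decision of the orthogonal score test, up to a nonasymptotic error bound. In regular models it is asymptotically equivalent to the Wilks test.
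3. **Semiparametric intervals** (Theorem 7). Two weighted profile-likelihood maximizations bound the remainder of a one-step estimator. The resulting interval is always valid, and is asymptotically the Wald interval under the $n^{-1/4}$ condition.
4. **Irregular models** (Theorem 8). If the bracketing numbers are finite, universal tests approach the power of every valid test at each fixed $n$.
5. **Lower bounds** (Theorem 9). With data-independent weights, $d$ nuisance parameters force a separation of order $\sqrt{d/n}$ instead of $1/\sqrt n$. No valid test of any kind can improve the $n^{-1/4}$ condition under our hypotheses.

As in [1], the model is assumed to be correctly specified. Unlike [1], we need to integrate or simulate under the single fitted density $q$. Constants are not optimized, and we make no claim about power in small samples.

### Conventions

Densities are taken with respect to a $\sigma$-finite measure $\mu$. Capital letters denote the corresponding laws, and $Pf=\int f\,dP$. Put $h(p,q)=\|\sqrt p-\sqrt q\|_{L^2(\mu)}$, so that $\frac12\|p-q\|_1\le h$ and $h^2\le \mathrm{KL}$. Let $z_\alpha=\Phi^{-1}(1-\alpha)$ and $0\log0=0$. Suprema are assumed measurable.

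The pilot density $q$ is everywhere positive. It and all other tuning inputs are fixed or computed from separate data, on which we condition. The letter $C$ denotes an absolute constant, except in statements about a specific model, where it may depend on the model.

## 2. The weighted e-process

**Theorem 1.** For each $i$, choose from $X_1,\dots,X_{i-1}$ a positive density $q_i$, a number $\gamma_i\in(0,1]$, and a function $f_i>-1$ with $f_i\ge-\gamma_i$ and $Q_if_i\le0$. Define
$$w_i=\frac{\gamma_i+f_i}{1+f_i},\qquad \Delta_t=\sup_{p\in\mathcal P}\sum_{i\le t}w_i(X_i)\log\frac{p(X_i)}{q_i(X_i)},\qquad E_t=e^{-\Delta_t}\prod_{i\le t}\bigl(1+f_i(X_i)\bigr).$$
Under every $p\in\mathcal P$, we have $\mathbb E E_\tau\le1$ for every finite stopping time $\tau$, and $\mathbb P(\sup_tE_t\ge1/\alpha)\le\alpha$.

*Proof.* We have $0\le w_i\le1$ and $(1+f_i)(1-w_i)=1-\gamma_i$. On $\{p>0\}$, the weighted arithmetic–geometric mean inequality gives
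$$(1+f_i)(q_i/p)^{w_i}\le(1+f_i)(1-w_i+w_iq_i/p)=1-\gamma_i+(\gamma_i+f_i)\,q_i/p=:e_i .$$
Since $\gamma_i+f_i\ge0$, we have $Pe_i\le1-\gamma_i+Q_i(\gamma_i+f_i)\le1$. Thus $E_t$ is bounded by the nonnegative supermartingale $\prod_{i\le t}e_i(X_i)$, which starts at one. Apply optional stopping and Ville's inequality. ∎

The displayed inequality is the minorization behind the EM algorithm, applied to a mixture that contains the unknown $p$. Taking $\gamma_i=1$ recovers the split and running-MLE statistics of [1].

## 3. The cost of the weighted maximum

Let the data have density $p_0$, which need not belong to $\mathcal P$. Let $H(u)$ be the logarithm of the smallest size of a family of functions that contains, for each $p\in\mathcal P$, some $U\ge\sqrt p$ with $\|U-\sqrt p\|_{L^2(\mu)}\le u$. Our efficiency results assume
$$n^{-1/2}\le\varepsilon\le\tfrac14,\qquad \int_{\varepsilon^2}^{\varepsilon}\sqrt{H(u)}\,du\le\sqrt n\,\varepsilon^2,\qquad \mathrm{KL}(p_0,q)\le\varepsilon^2. \tag{C1}$$
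This is the entropy condition of Wong and Shen [14], also used in [1], together with accuracy of the pilot. In a typical $d$-dimensional model, $n\varepsilon^2$ is $d$ up to logarithmic factors.

**Lemma 2.** Assume (C1). Let each $v_i$ be a function with values in $[\frac14,1]$, chosen from $X_1,\dots,X_{i-1}$. There is a random variable $Z\ge0$ with $\mathbb EZ\le Cn\varepsilon^2$ such that, almost surely, for all $p\in\mathcal P$,
$$\sum_{i\le n}v_i(X_i)\log\frac pq(X_i)\ \le\ \sum_{i\le n}(P-Q)v_i-\frac n{16}h^2(p,q)+Z .$$

*Proof.* We use a bracketing chain in the style of [14], adapted to predictable weights. Norms are in $L^2(P_0)$. Write
$$\mathbb M(y)=\sum_{i\le n}\{v_i(X_i)y(X_i)-P_0(v_iy)\}.$$
We use the following consequence of Jensen's inequality. If $\lambda>0$, $a\ge0$ and $\mathbb Ee^{\lambda Y_k}\le e^a$ for $k\le N$, then
$$\mathbb E\max_k(Y_k)_+\le\{a+\log(1+N)\}/\lambda. \tag{1}$$

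*Drift.* Let $\phi(x)=x-1$ on $[0,1]$ and $\phi(x)=\log x$ for $x\ge1$. This function is increasing and 1-Lipschitz, and $\log x\le\phi(x)\le x-1$. Put $y_p=\phi(\sqrt{p/p_0})$. The identity
$$2(\sqrt{pp_0}-p_0)=p-p_0-(\sqrt p-\sqrt{p_0})^2\tag{2}$$
and the bound $v_i\ge\frac14$ give
$$\sum_i v_i(X_i)\log\frac p{p_0}(X_i)\le 2\mathbb M(y_p)+\sum_i(P-P_0)v_i-\frac n4h^2(p,p_0). \tag{3}$$

*The chain.* Let $\delta_j=2^{-j}\varepsilon$, and let $J$ be the last index with $\delta_J\ge2\varepsilon^2$. Let $U_j$ be an upper bracket for $\sqrt p$ from a minimal family at scale $\delta_j$. Set $y^j=\phi(\min_{l\le j}U_l/\sqrt{p_0})$. Then
$$y^0\ge y^1\ge\dots\ge y^J\ge y_p,\qquad \|y^j-y_p\|\le\delta_j .$$
As $p$ varies, $(y^0,\dots,y^j)$ takes at most $e^{\bar H_j}$ values, where $\bar H_j=\sum_{l\le j}H(\delta_l)$. By (C1) and the monotonicity of $H$,
$$H(\varepsilon)\le2n\varepsilon^2,\qquad \sum_{j\le J}\delta_j\sqrt{\bar H_j}\le2\sum_{j\le J}\delta_j\sqrt{H(\delta_j)}\le4\sqrt n\,\varepsilon^2 .$$

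The last link satisfies $\mathbb M(y_p-y^J)\le n\delta_J\le4n\varepsilon^2$, because $y_p-y^J\le0$.

For the middle links, use $e^x\le1+x+x^2/2$ for $x\le0$. By successive conditioning, $\mathbb Ee^{\lambda\mathbb M(y)}\le e^{n\lambda^2\|y\|^2/2}$ whenever $y\le0$ and $\lambda>0$. Optimizing $\lambda$ in (1) gives
$$\sum_{j=1}^J\mathbb E\max_p\mathbb M(y^j-y^{j-1})_+\le\sum_{j=1}^J2\delta_j\sqrt{2n(1+\bar H_j)}\le Cn\varepsilon^2 .$$

For the first link, note that for $x\ge0$ and $\tau\in[0,1]$,
$$e^{\tau\phi(x)}\le1+\tau\phi(x)+\tau^2(x-1)^2/2 .$$
For $x\le1$ this is the preceding inequality. For $x\ge1$ the remainder is at most $\tau^2(x-1-\log x)\le\tau^2(x-1)^2/2$. Taking $\tau=v_i/16$, we find that
$$Y=\mathbb M(y^0)-\tfrac n{32}\|U_0/\sqrt{p_0}-1\|^2$$
satisfies $\mathbb Ee^{Y/16}\le1$. By (1), $\mathbb E\max_pY_+\le Cn\varepsilon^2$. Also $\|U_0/\sqrt{p_0}-1\|^2\le2h^2(p,p_0)+2\varepsilon^2$.

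Adding the links gives, simultaneously for all $p$,
$$\mathbb M(y_p)\le\tfrac n{16}h^2(p,p_0)+Z_1,\qquad Z_1\ge0,\quad \mathbb EZ_1\le Cn\varepsilon^2 .\tag{4}$$

*The pilot.* Put $r=\sqrt{q/p_0}$ and $k=2(r-1-\log r)\ge0$. Then $\log(p_0/q)=2(1-r)+k$, and $P_0k=\mathrm{KL}(p_0,q)-h^2(p_0,q)\le\varepsilon^2$. By (2) with $q$ in place of $p$,
$$\sum_iv_i(X_i)\log\frac{p_0}q(X_i)\le\sum_i(P_0-Q)v_i+n\varepsilon^2+2|\mathbb M(1-r)|+\sum_ik(X_i).\tag{5}$$
Martingale increments are orthogonal, so $\mathbb E|\mathbb M(1-r)|\le\sqrt n\,\varepsilon\le n\varepsilon^2$. Now combine (3), (4) and (5) with $h^2(p,p_0)\ge\frac12h^2(p,q)-\varepsilon^2$. ∎

**Proposition 3.** Assume (C1). In Theorem 1, take $q_i=q$ and $\gamma_i=\gamma$. Suppose that $Qf_i=0$, $|f_i|\le\gamma/2$, and
$$Pf_i\le\tfrac\gamma{16}\{h^2(p,q)+\varepsilon^2\}\quad\text{for all }p\in\mathcal P .$$
Then $\mathbb E(\Delta_n)_+\le C\gamma n(\varepsilon^2+\gamma^2)$.

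*Proof.* The functions $v_i=w_i/(2\gamma)$ take values in $[\frac14,\frac34]$. Write $h=h(p,q)$. Since
$$w_i=\gamma+(1-\gamma)\Bigl(f_i-\frac{f_i^2}{1+f_i}\Bigr),\qquad 0\le\frac{f_i^2}{1+f_i}\le\frac{\gamma^2}2,$$
we have $(P-Q)w_i\le\gamma(h^2+\varepsilon^2)/16+\gamma^2h/2$. Lemma 2 gives
$$\Delta_n\le2\gamma Z+\frac{\gamma n\varepsilon^2}{16}+n\sup_{h\ge0}\Bigl(\frac{\gamma^2h}2-\frac{\gamma h^2}{16}\Bigr).$$
The last supremum equals $\gamma^3$. ∎

This already gives nearly growth-optimal e-values. Suppose that $q\in\mathcal P$, that $f_i=f$ is fixed, and that $p_0=(1+f)q$. Then
$$\mathbb E\log E_n\ge n\,\mathrm{KL}(p_0,q)-C\gamma n(\varepsilon^2+\gamma^2).$$
By Jensen's inequality, no e-value for $\mathcal P$ has expected logarithm above $n\,\mathrm{KL}(p_0,q)$. When $\gamma=O(n^{-1/2})$, the gap is $O(\sqrt n\,\varepsilon^2)$.

## 4. Full power from one call

It remains to remove the loss from Markov's inequality. We choose the bets $f_i$ so that the wealth tracks the conditional rejection probability of a Gaussian test. Related strategies appear in [13, 15]. Proposition 3 allows this to be done for a general composite null with one call.

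Fix $\eta\in(0,1]$, $b\ge1$, and scores $s=(s_1,\dots,s_K)$ with
$$Qs_j=0,\qquad Qs_j^2\le1,\qquad|s_j|\le b .$$
These requirements involve only the known density $q$. Put
$$S_i=n^{-1/2}\sum_{l\le i}s(X_l),\qquad T_n=\max_jS_{n,j},\qquad \kappa=\log(eK).$$
Let $G\sim N(0,\Sigma)$ with $\Sigma=Qss^\top$, and let $c$ be the $(1-\alpha)$-quantile of $\max_jG_j$. The *plug-in score test* rejects when $T_n>c$. It has no finite-sample guarantee.

For power we assume Neyman orthogonality, in the form of a second-order bound on the bias:
$$Ps_j\le b\{h^2(p,q)+\varepsilon^2\}\qquad\text{for all }p\in\mathcal P,\ j\le K. \tag{C2}$$

**Construction.** Fix a $C^3$ function $\chi$ with $0\le\chi'\le2$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Following [16], smooth the maximum by $m(z)=\beta^{-1}\log\sum_je^{\beta z_j}$, with $\beta=3\kappa/\eta$. Define
$$g(z)=\chi\Bigl(\frac{3(m(z)-c)}\eta-2\Bigr),\qquad u_i(z)=\mathbb E\,g\bigl(z+\sqrt{1-i/n}\;G\bigr),$$
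$$\zeta=\frac{\Phi(z_\alpha+\eta/3)-\Phi(z_\alpha)}3,\qquad\gamma=\frac{96\,b}{\eta\zeta\sqrt n}.$$
If $\gamma>1$, set $E_n=1$. Otherwise start from $W_0=\alpha$ and set
$$f_i(x)=\frac{\mathbf 1\{W_{i-1}\ge\zeta\}}{W_{i-1}\sqrt n}\,\nabla u_i(S_{i-1})\cdot s(x),\qquad W_i=W_{i-1}\bigl(1+f_i(X_i)\bigr).$$
Let $E_n=e^{-\Delta_n}W_n/\alpha$ be the statistic of Theorem 1. It requires one call. Reject when $E_n\ge1/\alpha$.

**Theorem 4.** This test has level $\alpha$ for every $\mathcal P$ and every $n$. If (C1) and (C2) hold, then under $p_0$,
$$\mathbb P\bigl(T_n\ge c+\eta\ \text{ and }\ E_n<1/\alpha\bigr)\le C_\alpha\,\eta^{-7}\rho,\qquad \rho=b\sqrt n\,\varepsilon^2+b^3\kappa^4\varepsilon ,$$
where $C_\alpha$ depends only on $\alpha$.

The construction does not use $\varepsilon$.

*Proof. Step 1: the smoothed test.* Since $\max_jz_j\le m(z)\le\max_jz_j+\eta/3$,
$$\mathbf 1\{\max_jz_j\ge c+\eta\}\le g(z)\le\mathbf 1\{\max_jz_j>c+\eta/3\}.$$
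The Gaussian isoperimetric inequality states that if $F$ is a 1-Lipschitz function of a standard Gaussian vector and $\mathbb P(F\le c)\ge\Phi(a)$, then $\mathbb P(F\le c+t)\ge\Phi(a+t)$ for $t\ge0$. It applies to $F=\max_jG_j$ and gives
$$u_0(0)=\mathbb Eg(G)\le\alpha-3\zeta. \tag{6}$$
Also $\zeta\ge\eta/C_\alpha$.

Let $\|\cdot\|_1$ denote the sum of the absolute entries of an array. The gradient $\pi=\nabla m$ is a probability vector, and $\partial_k\pi_j=\beta(\pi_j\mathbf 1_{j=k}-\pi_j\pi_k)$. Hence $\|\nabla^2m\|_1\le2\beta$ and $\|\nabla^3m\|_1\le6\beta^2$. By the chain rule and averaging, $\nabla u_i$ has nonnegative entries and
$$\|\nabla u_i\|_1\le6/\eta,\qquad\|\nabla^2u_i\|_1\le C\kappa/\eta^2,\qquad\|\nabla^3u_i\|_1\le C\kappa^2/\eta^3. \tag{7}$$

*Step 2: validity and the penalty.* If $\gamma>1$, the test never rejects. The asserted bound is then trivial, because $\gamma\le C_\alpha\eta^{-2}b/\sqrt n\le C_\alpha\eta^{-2}\rho$.

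Suppose that $\gamma\le1$. By (7), $f_i$ is a nonnegative combination of the $s_j$ whose coefficients sum to at most $\gamma/(16b)$. So $Qf_i=0$ and $|f_i|\le\gamma/16$, and Theorem 1 gives validity. Under (C1) and (C2), Proposition 3 applies, and
$$\mathbb P(\Delta_n>\zeta)\le\frac{C\gamma n(\varepsilon^2+\gamma^2)}\zeta\le C_\alpha\Bigl(\frac{b\sqrt n\,\varepsilon^2}{\eta^3}+\frac{b^3}{\eta^7\sqrt n}\Bigr).\tag{8}$$

*Step 3: the tracking error.* Let
$$r_i=u_i(S_i)-u_{i-1}(S_{i-1})-n^{-1/2}\nabla u_i(S_{i-1})\cdot s(X_i).$$
We have $u_{i-1}(z)=\mathbb Eu_i(z+G/\sqrt n)$. Expand $u_i$ around $S_{i-1}$ in the first two terms of $r_i$. Using (7) and $\mathbb E\max_j|G_j|^3\le C\kappa^{3/2}$, we obtain
$$r_i=\frac1{2n}\bigl\langle\nabla^2u_i(S_{i-1}),\ s(X_i)s(X_i)^\top-\Sigma\bigr\rangle+r_i',\qquad|r_i'|\le\frac{C\kappa^4b^3}{\eta^3n^{3/2}} .$$
The first term is bounded in absolute value by $C\kappa b^2/(\eta^2n)$. Its conditional mean is bounded in absolute value by $C\kappa b^2\varepsilon/(\eta^2n)$, because $|(P_0-Q)s_js_k|\le2b^2\varepsilon$. Apply Doob's $L^2$ inequality to the centered part and use $n^{-1/2}\le\varepsilon$. Markov's inequality then gives
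$$\mathbb P\Bigl(\max_{i\le n}\Bigl|\sum_{l\le i}r_l\Bigr|>\zeta\Bigr)\le C_\alpha\frac{\kappa^4b^3\varepsilon}{\eta^4}.\tag{9}$$

*Step 4: conclusion.* Suppose that neither event in (8) and (9) occurs. We have $W_0\ge\zeta$. If $W_0,\dots,W_{i-1}\ge\zeta$, then telescoping and (6) give
$$W_i=\alpha+u_i(S_i)-u_0(0)-\sum_{l\le i}r_l\ \ge\ u_i(S_i)+2\zeta .$$
By induction this holds for all $i\le n$. If $T_n\ge c+\eta$, then $u_n(S_n)=1$, and so $\alpha E_n\ge(1+2\zeta)e^{-\zeta}\ge1$. ∎

**Corollary 5.** Let $p_0\in\mathcal P$, where both may depend on $n$. Suppose that (C1) and (C2) hold with probability tending to one over the pilot sample, for deterministic sequences $\varepsilon,b,K$ with $\rho\to0$. Suppose also that $T_n-c$ has a continuous limit law that gives mass $\alpha$ to $(0,\infty)$. Take $\eta\to0$ with $\eta^{-7}\rho\to0$.

Then the universal test and the plug-in score test agree with probability tending to one. This holds under $p_0$ and under every contiguous sequence of laws for the full sample.

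*Proof.* The event $\{T_n\ge c+\eta\}$ has probability $\alpha+o(1)$ and differs from $\{T_n>c\}$ by an event of probability $o(1)$. By Theorem 4 it is contained in our rejection event, up to probability $o(1)$. Our rejection event has probability at most $\alpha$. Hence the symmetric difference has probability $o(1)$, and contiguity preserves this. ∎

We now verify the hypotheses for parametric nulls, allowing unbounded scores.

**Corollary 6.** Let $\mathcal P=\{p_\theta:\theta\in\Theta\}$ consist of positive densities, with $\Theta\subset\mathbb R^d$ compact. Let $p_0=p_{\theta_0}$ with $\theta_0$ interior. Assume:

1. $|\sqrt{p_\theta}-\sqrt{p_{\theta'}}|\le F|\theta-\theta'|$ for some $F\in L^2(\mu)$, and $P_\theta\ne P_0$ for $\theta\ne\theta_0$.
2. Near $\theta_0$, the map $\theta\mapsto\sqrt{p_\theta}\in L^2(\mu)$ has a Lipschitz derivative $\frac12\dot\ell_\theta\sqrt{p_\theta}$, and $\mathrm{KL}(p_0,p_\theta)=O(|\theta-\theta_0|^2)$. The Fisher information at $\theta_0$ is nonsingular.
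3. We are given $\mathbb R^k$-valued functions $t_\theta$ such that $\theta\mapsto t_\theta\sqrt{p_\theta}$ is $L^2(\mu)$-continuous at $\theta_0$. Under $P_0$, $t_{\theta_0}$ has mean zero and nonsingular covariance $V$, and is uncorrelated with $\dot\ell_{\theta_0}$.
4. We have a $\sqrt{n_1}$-consistent estimator $\hat\theta\in\Theta$ from $n_1=\lceil n/\log n\rceil$ further observations.

For a nonempty set $\mathcal A$ of unit vectors, put $T(z)=\sup_{a\in\mathcal A}a\cdot z/\sqrt{a^\top Va}$. Let $c_0$ be the $(1-\alpha)$-quantile of $T$ under $N(0,V)$. Then a universal test with one call, constructed without knowledge of $\theta_0$, agrees with the test
$$T\Bigl(n^{-1/2}\sum_it_{\theta_0}(X_i)\Bigr)>c_0$$
with probability tending to one, under $p_0$ and all contiguous alternatives.

Take $t_\theta$ to be the efficient score for $k$ tested parameters.

- If $\mathcal A$ is the sphere, the comparison test is the efficient $\chi^2_k$ score test. Under the classical conditions it is asymptotically equivalent to the Wilks test [17, Ch. 16].
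- If $k=1$ and $\mathcal A=\{1\}$, it attains the one-sided local power envelope [17, Ch. 15].

Other choices of $t_\theta$, with $\mathcal A$ the coordinate vectors, give maximum-score tests, such as the test for an extra mixture component over a grid of locations. Since $n_1=o(n)$, the pilot sample has no first-order cost.

*Proof.* Take $q=p_{\hat\theta}$, $\varepsilon=(\log n)/\sqrt n$, $b=\log n$ and $\eta=1/\log n$. The bounds below hold with probability tending to one, and limits are in probability. Assumption 1 gives $H(u)\le C\log(1/u)$ for $u\le\frac14$. Also $\mathrm{KL}(p_0,q)=O_P((\log n)/n)$. Thus (C1) holds.

*Bounded orthogonal scores.* Write $t=t_{\hat\theta}$ and $e=(1,\dot\ell_{\hat\theta})$, and let $(t_0,e_0)$ be their counterparts at $\theta_0$. With $I=\mathbf 1\{|t|+|e|\le\sqrt b\}$, set
$$\hat t=I\,(t-Ae),\qquad A=Q[I\,te^\top]\,Q[I\,ee^\top]^{-1}.$$
Then $Q[\hat te^\top]=0$ exactly.

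By Markov's inequality, $Q(I=0)\to0$, and hence $P_0(I=0)\to0$. With the continuity assumptions, this gives $I\,(t,e)\sqrt q\to(t_0,e_0)\sqrt{p_0}$ in $L^2(\mu)$. Therefore $A\to0$, $|\hat t|\le\sqrt b$ and $Q\hat t\hat t^\top\to V$. Since $\sqrt b\,h(p_0,q)\to0$, we also have $\hat t\to t_0$ in $L^2(P_0)$.

Let $(a_j)$ be a minimal $\eta$-net of $\mathcal A$, and put $s_j=a_j\cdot\hat t/\{Q(a_j\cdot\hat t)^2\}^{1/2}$. If a score is undefined or exceeds $b$ in absolute value, do not reject. This preserves validity and happens with probability tending to zero. We have $K\le C(\log n)^k$, so $\eta^{-7}\rho\to0$.

*Condition (C2).* Since $Q\hat t=0$,
$$P_\theta\hat t=\int\hat t\,(\sqrt{p_\theta}-\sqrt q)^2\,d\mu+2\int\hat t\sqrt q\,(\sqrt{p_\theta}-\sqrt q)\,d\mu .$$
The first term has norm at most $\sqrt b\,h^2(p_\theta,q)$. The second has norm at most $C|\theta-\hat\theta|^2$. Inside a fixed small ball around $\theta_0$, this follows from Taylor's theorem and $Q[\hat t\dot\ell_{\hat\theta}^\top]=0$. Outside the ball, the term is bounded and $|\theta-\hat\theta|$ is bounded below.

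Compactness, identifiability and nonsingular information give $|\theta-\theta_0|\le Ch(p_\theta,p_0)$ on $\Theta$. Hence
$$|P_\theta\hat t|\le(\sqrt b+C)\{h^2(p_\theta,q)+\varepsilon^2\},$$
which implies (C2) for large $n$.

*The limit.* The last display also gives $\sqrt n\,P_0\hat t\to0$. Hence $n^{-1/2}\sum_i(\hat t-t_0)(X_i)\to0$, and
$$T_n=T\Bigl(n^{-1/2}\sum_it_0(X_i)\Bigr)+o_P(1).$$
The function $T$ is convex and has no local maximum. Each of its level sets therefore lies in the boundary of a convex set and has measure zero. Under $N(0,V)$, the distribution function of $T$ is thus continuous, and it is strictly increasing on the range of $T$. It follows that $c\to c_0$, and Corollary 5 applies. ∎

## 5. Semiparametric confidence intervals

Now let $\mathcal P$ be the whole model, and let $\psi:\mathcal P\to\mathbb R$ be any functional. From pilot data take $q$, a number $\hat\psi$, and a function $s$ with $Qs=0$ and $|s|\le b$. Typically $\hat\psi=\psi(q)$ and $s$ is the influence function at $q$. The one-step estimator and its remainder are
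$$\tilde\psi=\hat\psi+\frac1n\sum_is(X_i),\qquad R(p)=\psi(p)-\hat\psi-Ps .$$
The usual theory assumes that $R(p_0)$ is negligible. We bound it from the data.

Fix $\delta\in(0,\alpha/4)$, put $v_\pm=\frac12\mp s/(4b)$, and define
$$B_\pm=\sup_{p\in\mathcal P}\Bigl\{\pm(\psi(p)-\hat\psi)+\frac{4b}n\sum_iv_\pm(X_i)\log\frac pq(X_i)\Bigr\}+\frac{4b}n\log\frac1\delta .$$
These quantities depend on the model only through two weighted profile likelihoods. Finally, put
$$\bar\sigma^2=\frac1n\sum_is(X_i)^2+b^2\sqrt{\frac{\log(1/\delta)}{2n}},\qquad\omega=\frac{z_{(\alpha-4\delta)/2}\,\bar\sigma}{\sqrt n}+\frac{2b}{\delta n},$$
$$\mathrm{CI}=[\,\tilde\psi-\omega-B_-,\ \tilde\psi+\omega+B_+\,].$$

**Theorem 7.**

(a) For every $\mathcal P$, $\psi$, $n$ and $p_0\in\mathcal P$, we have $\mathbb P(\psi(p_0)\in\mathrm{CI})\ge1-\alpha$.

(b) Suppose that (C1) holds and that $|R(p)|\le\frac b4\{h^2(p,q)+\varepsilon^2\}$ on $\mathcal P$. Then
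$$\mathbb E(B_\pm)_+\le Cb\{\varepsilon^2+n^{-1}\log(1/\delta)\}.$$

(c) Fix $p_0\in\mathcal P$ and $b$, and take $\delta=n^{-1/4}$. Suppose that the hypotheses of (b) hold with probability tending to one, with $\varepsilon=o(n^{-1/4})$. Suppose that $s\to s_0$ in $L^2(P_0)$ in probability, where $P_0s_0=0$ and $P_0s_0^2=\sigma_0^2$. Then the endpoints of CI are
$$\psi(p_0)+\frac1n\sum_is_0(X_i)\ \pm\ \frac{z_{\alpha/2}\,\sigma_0}{\sqrt n}+o_P(n^{-1/2}).$$
If $s_0$ is the efficient influence function, CI therefore attains the semiparametric efficiency bound.

*Proof.* (a) For any function $v$ with values in $[0,1]$, the arithmetic–geometric mean inequality gives
$$P_0(q/p_0)^v\le1-P_0v+Qv\le e^{-(P_0-Q)v}.$$
By independence and Markov's inequality, with probability at least $1-\delta$,
$$n(P_0-Q)v\le\sum_iv(X_i)\log\frac{p_0}q(X_i)+\log\frac1\delta .$$
Since $(P_0-Q)v_\pm=\mp P_0s/(4b)$, we obtain
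$$\mathbb P\bigl(-B_-\le R(p_0)\le B_+\bigr)\ge1-2\delta. \tag{10}$$

Let $\sigma^2=\operatorname{Var}_{P_0}s$ and $D=n^{-1/2}\sum_i(s(X_i)-P_0s)$. Hoeffding's inequality gives $\sigma\le\bar\sigma$ with probability at least $1-\delta$.

By the mean central limit theorem [18], the Wasserstein-1 distance between the law of $D$ and $N(0,\sigma^2)$ is at most $P_0|s-P_0s|^3/(\sigma^2\sqrt n)\le2b/\sqrt n$. The final bound is trivial if $\sigma=0$. Coupling and Markov's inequality give
$$\mathbb P\Bigl(|D|>z_{(\alpha-4\delta)/2}\,\sigma+\frac{2b}{\delta\sqrt n}\Bigr)\le\alpha-3\delta .$$
Since $\psi(p_0)=\tilde\psi-D/\sqrt n+R(p_0)$, a union bound proves (a).

(b) Apply Lemma 2 with $v_i=v_\pm$. It gives
$$B_\pm\le\sup_p\Bigl\{\pm R(p)-\frac b4h^2(p,q)\Bigr\}+\frac{4b}n\Bigl(Z+\log\frac1\delta\Bigr),$$
and the supremum is at most $b\varepsilon^2/4$.

(c) With probability tending to one, $|R(p_0)|\le b\varepsilon^2/2$. Together with (10) and (b), this gives $B_\pm=o_P(n^{-1/2})$. Also $\sqrt n\,\omega\to z_{\alpha/2}\sigma_0$ in probability. Finally, $D=n^{-1/2}\sum_is_0(X_i)+o_P(1)$ by Chebyshev's inequality. ∎

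**Example: the mean outcome under treatment.** Let $X=(W,A,Y)\in[0,1]^d\times\{0,1\}^2$. Suppose that each $p(\cdot,a,y)$ lies in a fixed Hölder ball of order $\beta>d/2$ and is bounded below by a fixed positive constant. Write $\pi_p=P(A=1\mid W)$ and $m_p=P(Y=1\mid A=1,W)$. The target is $\psi(p)=Pm_p$, and the propensity $\pi_p$ is unknown.

Let $q$ be the maximum likelihood estimator from $\lceil n/\log n\rceil$ further observations. Put $\hat\psi=\psi(q)$ and $s=A(Y-m_q)/\pi_q+m_q-\psi(q)$. Then $s$ is bounded, and
$$|R(p)|=\bigl|P[(m_p-m_q)(1-\pi_p/\pi_q)]\bigr|\le Ch^2(p,q).$$
Here $H(u)\le Cu^{-d/\beta}$, and $\mathrm{KL}\le Ch^2$ on the model. By the convergence rate of the maximum likelihood estimator [14], (C1) holds with probability tending to one for
$$\varepsilon=n^{-\beta/(2\beta+d)}\log n=o(n^{-1/4}).$$
So for a large enough constant $b$, CI has finite-sample coverage and is asymptotically the usual doubly robust Wald interval.

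## 6. Arbitrary tests in irregular models

Condition (C2) can fail at singular points of the null, and some models have no scores at all. Universal tests still lose arbitrarily little power if we allow more calls. The construction below builds on Harrison's importance-sampling p-values [19]. It is meant as a possibility result, since the number of calls is large.

Let $A$ be any rejection region for samples of size $n$. For such a sample $y$, put
$$L_p(y)=\prod_i\frac{p(y_i)}{q(y_i)},\qquad \Lambda=\sup_{p\in\mathcal P}L_p,\qquad A_M=A\cap\{\Lambda\le M\},$$
where $M\ge1$. Let $Y_0$ be the observed sample. Simulate $Y_1,\dots,Y_B$ independently from $Q^n$, and let $\mathcal I=\{j:Y_j\in A_M\}$. For an integer $r\ge1$, define
$$\hat\pi=\frac1{B+1}\Bigl(\sum_{(j_1,\dots,j_r)\in\mathcal I^r}\ \sup_{p\in\mathcal P}\prod_{l=1}^rL_p(Y_{j_l})\Bigr)^{1/r}.$$
Each supremum is one call on a pooled sample. Reject when $Y_0\in A_M$ and $\hat\pi\le\alpha$.

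**Theorem 8.**

(a) This test has level $\alpha$ for every $\mathcal P$ and all choices of $q,A,M,B,r$.

(b) Let $0<\eta<\alpha/6$, and suppose that $P^n(A_M)\le\alpha-6\eta$ for all $p\in\mathcal P$. Suppose that there are $N\ge2$ functions $\bar p_k$ with $\int\bar p_k\,d\mu\le1+\eta/n$ such that each $p\in\mathcal P$ lies below one of them. Take
$$B=\lceil3M\eta^{-2}\log(N/\eta)\rceil,\qquad r=\lceil\eta^{-1}\log N\rceil .$$
Then, given any $Y_0\in A_M$, the test rejects with probability at least $1-\eta$. It uses at most $N^{C\eta^{-1}\log(M/\eta)}$ calls.

*Proof.* (a) Fix $p\in\mathcal P$ and put $\pi_p=(B+1)^{-1}\sum_{j\in\mathcal I}L_p(Y_j)$. Expanding the $r$th power shows that $\pi_p\le\hat\pi$. Let $\mathbb E_Q$ denote expectation when all $B+1$ samples are drawn from $Q^n$. By change of measure and exchangeability, the type I error is at most
$$\mathbb E_Q\bigl[L_p(Y_0)\mathbf 1\{0\in\mathcal I,\ \pi_p\le\alpha\}\bigr]=\mathbb E_Q\bigl[\pi_p\mathbf 1\{\pi_p\le\alpha\}\bigr]\le\alpha .$$

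(b) Discard any $\bar p_k$ that dominates no member of $\mathcal P$. Put $U_k=\mathbf 1_{A_M}\min(M,L_{\bar p_k})$. If $p\le\bar p_k$, then $\mathbf 1_{A_M}L_p\le U_k$ and
$$Q^nU_k\le P^n(A_M)+e^\eta-1\le\alpha-4\eta .$$
Each $U_k$ takes values in $[0,M]$ and has variance at most $M$. Apply Bernstein's inequality and a union bound. With probability at least $1-Ne^{-B\eta^2/(3M)}\ge1-\eta$, every $k$ satisfies
$$\frac1{B+1}\sum_{j=0}^BU_k(Y_j)\le\frac M{B+1}+\alpha-3\eta\le\alpha-2\eta .$$
For indices in $\mathcal I$, we have $\sup_p\prod_lL_p(Y_{j_l})\le\sum_k\prod_lU_k(Y_{j_l})$. Therefore
$$\hat\pi\le N^{1/r}(\alpha-2\eta)\le e^\eta(\alpha-2\eta)\le\alpha .$$

Finding $\mathcal I$ takes $B+1$ calls. Each supremum in $\hat\pi$ depends only on a multiset of indices, so at most $\binom{B+r}r\le(e(B+r)/r)^r$ further calls are needed. Since $B/r\le CM\eta^{-2}$ and $r\le2\eta^{-1}\log N$, the stated bound follows. ∎

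Under the bracketing hypothesis, $\Lambda$ is finite almost everywhere, so $A_M$ increases to $A$ up to a null set. Randomized tests are covered by attaching a uniform variable to each sample. Any level-$\alpha$ test can then be reduced to level $\alpha-6\eta$ at a cost of at most $6\eta/\alpha$ in power.

Consequently, **if $\mathcal P$ has finite $L^1$ bracketing numbers, the supremum of the power of universal tests against any alternative density equals the finite-sample power envelope.** If $N$ grows polynomially in $n$ and $\Lambda$ is bounded in probability, polynomially many calls suffice for any fixed accuracy.

## 7. Two lower bounds

A *fixed-weight* test makes its calls on the observed sample, using nonzero weight vectors that are independent of the data. It may use the values and maximizers returned, the data, and external randomness in any way. The split, cross-fit, $K$-fold, subsampled and running-MLE tests of [1] are of this type, with any numerator and any splitting ratio.

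**Theorem 9.**

(a) *The weights must depend on the data.* Let $\mathcal P=\{N((0,\nu),I_{d+1}):\nu\in\mathbb R^d,\ |\nu|\le\sqrt d\}$. Let $P_*=N((t,0),I_{d+1})$ with $|t|\le\frac14\sqrt{d/n}$. Every universal fixed-weight test with $J$ calls has power at most $\alpha+3Je^{-d/32}$ against $P_*$.

(b) *The threshold $n^{-1/4}$ is sharp.* Suppose that $\sqrt n\,\varepsilon^2\to a\in(0,\infty)$. For large $n$ there are $\mathcal P$, $q\in\mathcal P$ and one score $s$ satisfying (C1) and (C2) with $p_0=q$ and $b=16$, and alternatives contiguous to $Q^n$, with the following property. The score test has power tending to $\Phi(a-z_\alpha)>\alpha$, while every level-$\alpha$ test of $\mathcal P$ has power at most $\alpha+o(1)$.

*Proof.* (a) Condition on the weights and consider one call. Normalize so that $\sum_iw_i=1$. Put $n_e=1/\sum_iw_i^2\in[1,n]$ and $(\bar x_0,\bar x')=\sum_iw_iX_i$. Relative to $N(0,I)$, the weighted log-likelihood of a mean $m$ is $m\cdot(\bar x_0,\bar x')-|m|^2/2$.

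Under $P_*$, we have $n_e|\bar x'|^2\sim\chi^2_d$ and $\sqrt{n_e}\,\bar x_0\sim N(\sqrt{n_e}\,t,1)$. Standard tail bounds show that, outside an event of probability at most $e^{-d/16}+2e^{-d/32}$,
$$n_e|\bar x'|^2\ge d/2,\qquad n_e\bar x_0^2\le d/4 .$$
When these inequalities hold, the weighted log-likelihood of $P_*$ is at most $\bar x_0^2/2\le d/(8n_e)$. The null parameter $\nu$ of length $\sqrt{d/(2n_e)}$ in the direction of $\bar x'$ achieves at least $d/(4n_e)$.

So with probability at least $1-3Je^{-d/32}$, all calls return the same answers for $\mathcal P$ as for $\mathcal P\cup\{P_*\}$. A universal test has level $\alpha$ for the latter class. This proves (a).

(b) Let $N+1=\lfloor e^{n\varepsilon^2}\rfloor$. Let $\mu$ be the uniform law on $\{\pm1\}^{N+1}$, with coordinates $x_0,\dots,x_N$. Put
$$q=1,\qquad s=x_0,\qquad p_*=1+\varepsilon^2x_0,\qquad p_j=p_*\,(1+\varepsilon x_j/2),$$
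and $\mathcal P=\{q,p_1,\dots,p_N\}$. Since $H(u)\le n\varepsilon^2$, (C1) holds. The event $\{x_j=1\}$ shows that $h(p_j,q)\ge\varepsilon/4$. Hence $P_js=\varepsilon^2\le16h^2(p_j,q)$, which gives (C2).

The laws $P_*^n$ are contiguous to $Q^n$, because their likelihood ratios have bounded second moments $(1+\varepsilon^4)^n$. Under $P_*^n$, $T_n$ converges in law to $N(a,1)$, and $c=z_\alpha$. On the other hand,
$$\chi^2\Bigl(\frac1N\sum_jP_j^n,\ P_*^n\Bigr)=\frac{(1+\varepsilon^2/4)^n-1}N\longrightarrow0 .$$
Thus $P_*^n$ is within $o(1)$ in total variation of a mixture of null laws. ∎

The model in (a) shows the size of the improvement. Take $d=\lfloor n^{a}\rfloor$ with $0<a<\frac12$, and $t=\tau/\sqrt n$ with $\tau>0$ fixed. Every universal fixed-weight test with polynomially many calls has limiting power at most $\alpha$.

For the test of Theorem 4, let $q$ be the null maximum likelihood fit from $\lceil n/\log n\rceil$ further observations. Let $s$ be the first coordinate, clipped at $\pm\frac12\log n$ and standardized, and take $b=1/\eta=\log n$. Then $Ps=0$ throughout the null, so (C2) holds. Covering the parameter ball gives $H(u)\le Cd\log(d/u)$ for $u\le\frac14$, so (C1) holds with probability tending to one for $\varepsilon^2=d(\log n)^2/n$. By Corollary 5, one weighted call gives limiting power $\Phi(\tau-z_\alpha)$. This equals the power of the Neyman–Pearson test that knows the nuisance parameter.
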